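\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\sym}{sym}

\title{The sharp bound for the Chow--Hamilton volume\\
of a negatively curved three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
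\maketitle

\begin{abstract}
Chow and Hamilton conjectured that the cross curvature flow takes every
negatively curved metric on a closed three-manifold to the hyperbolic one.
Their conjecture predicts that the integral of the square root of the
determinant of the Einstein tensor is at most the hyperbolic volume. We prove
this inequality, as a case of a sharp bound for the degree of a map in terms
of scalar curvature. We deduce asymptotically sharp estimates for the change
of hyperbolic volume under Dehn filling and drilling.
\end{abstract}

\section{Introduction and main results}

Let $(N,g)$ be a closed three-dimensional manifold with negative sectional
curvature, and let $P=\Ric-\frac12\Sc\, g$ be its Einstein tensor, regarded as
an endomorphism. For a unit vector $v$, the number $\ip{Pv}{v}$ is minus the
sectional curvature of the plane $v^\perp$. Hence $P$ is positive definite, and
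we can set
\begin{equation}\label{defV}
\V(N,g)=\int_N\sqrt{\det P}\,d\mu_g .
\end{equation}
This number is scale invariant, and it equals the volume if $g$ is hyperbolic.

Chow and Hamilton \cite{CH} introduced the \emph{cross curvature flow}
\begin{equation}\label{xcf}
\frac{\partial g}{\partial t}=2\,(\det P)\,g(P^{-1}\cdot\,,\cdot)
\end{equation}
and proved that $\V$ is nondecreasing along it. They conjectured that, after
rescaling, every solution converges to a hyperbolic metric $g_{\rm hyp}$. If
so, no negatively curved metric can have $\V$ larger than
$\vol(N,g_{\rm hyp})$, and a single such metric would refute the conjecture.
We settle the question of whether one exists. Below, $\Sc_-=\max\{-\Sc,0\}$.

\begin{theorem}\label{main}
Let $(N,g)$ be a closed connected oriented three-manifold with negative
sectional curvature.
\begin{itemize}
\item[\rm(a)] For every closed connected oriented Riemannian three-manifold
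$X$ and every continuous map $f:X\to N$,
\begin{equation}\label{degree}
|\deg f|\;\V(N,g)\le\int_X\Big(\frac{\Sc_-}{6}\Big)^{3/2}d\mu_X .
\end{equation}
\item[\rm(b)] If $g_{\rm hyp}$ is a hyperbolic metric on $N$, then
$\V(N,g)\le\vol(N,g_{\rm hyp})$.
\end{itemize}
\end{theorem}

Part (b) is part (a) for the identity map from $(N,g_{\rm hyp})$ to $(N,g)$.
The metric $g_{\rm hyp}$ always exists, by Perelman's geometrization theorem
(see \cite{KL}), and the nonorientable case follows by passing to the double
cover. Equality in (b) holds for an infinite-dimensional family of metrics.
Indeed, let $N$ be a closed uniformly convex spacelike hypersurface in the
quotient of the future cone of $\R^{3,1}$ by a torsion-free cocompact lattice.
Then $\sqrt{\det P}$ is its Gauss curvature, that is, the Jacobian of its Gauss
map onto the hyperbolic manifold.

The theorem has consequences which concern hyperbolic manifolds only.

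\begin{corollary}\label{dehn}
Let $M$ be an orientable hyperbolic three-manifold of finite volume.
\begin{itemize}
\item[\rm(a)] Let $C_1,\dots,C_k$ be disjoint embedded cusp neighbourhoods,
and let $M'$ be obtained by Dehn filling along slopes of lengths
$\ell_i>2\pi$ on $\partial C_i$. Then
\[
\vol(M')\ge\vol(M)-\sum_{i=1}^k\vol(C_i)
\Big(1-\sqrt{1-(2\pi/\ell_i)^2}\Big).
\]
In particular, $\vol(M')\ge(1-(2\pi/\ell_{\min})^2)^{1/2}\vol(M)$.
\item[\rm(b)] If $M$ is closed and $\gamma$ is a simple closed geodesic of
length $\lambda$ with an embedded tube of radius $\varrho$, then
\[
\vol(M\setminus\gamma)\ge\vol(M)+\frac{\pi\lambda}{2}\,(1-e^{-2\varrho}).
\]
\end{itemize}
All volumes refer to the complete hyperbolic metrics.
\end{corollary}

Let us review what was known. The flow \eqref{xcf} exists for a short time
\cite{Bu} and is stable at a hyperbolic metric \cite{KY}. For the spacelike
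hypersurfaces above it is the Gauss curvature flow, and it converges by the
work of Andrews, Chen, Fang and McCoy \cite{ACFM}. These results give Theorem
\ref{main}(b) only for metrics near $g_{\rm hyp}$ or of this special form. We
do not prove the convergence of \eqref{xcf} in general.

For general metrics, the closest result is the real Schwarz lemma of Besson,
Courtois and Gallot \cite{BCG}. It shows that
$\vol(N,g)\le\vol(N,g_{\rm hyp})$ if all sectional curvatures of $g$ are at
most $-1$. This bound depends on the least negative curvature in the whole
manifold, whereas \eqref{defV} takes account of all three principal sectional
curvatures at every point. For hyperbolic $N$, inequality \eqref{degree} is a
form of the three-dimensional case of a conjecture of Schoen \cite{Sch}. It is
known through the Ricci flow with surgery (see \cite{An,KL}), which our proof
does not use. An integral scalar curvature bound for the simplicial volume,
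with a dimensional constant, is given in all dimensions in \cite{OA}. Part (b)
is also a curved counterpart of Serre's inequality \cite{Se} for periodic
divergence-free positive tensors.

Futer, Kalfagianni and Purcell \cite{FKP} proved the last inequality in
Corollary \ref{dehn}(a) with the exponent $3/2$ in place of $1/2$. The first
inequality in (a) and the one in (b) agree to leading order with the
asymptotics of Neumann and Zagier \cite{NZ} for long slopes. Hodgson and
Kerckhoff \cite{HK} obtained asymptotically sharp estimates by cone
deformations, for slopes of large normalized length and for short geodesics.
Ours hold in the whole range of the $2\pi$ theorem and for geodesics of any
length.

One step of our proof resembles the treatment of flows by powers of the $m$-th mean
curvature $H_m$ by Cabezas-Rivas and Sinestrari \cite{CRS}. Their equation is
degenerate and not concave. They compensate with two properties of $H_m$: its
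linearization $c^{ij}$ has divergence structure, which gives regularity around
points of nondegenerate curvature, and $H_m^{1/m}$ is concave. Similar
properties appear here, for $m=2$, in a problem which involves no hypersurface. The
shape operator is replaced by the stretch $S$ in the polar decomposition
$dh=\Phi S$ of a map $h:X\to N$ that minimizes a penalized version of
$\int\tr S$. This problem is also very degenerate. However, where $S$ is
invertible, the rotation $\Phi$ is governed to first order by an elliptic
equation $\partial_i(c^{ij}\partial_j\phi)=0$, and concavity gives a sign to the
second order term. The outcome is a one-sided Gauss equation, which bounds the
Jacobian of $h$ by the scalar curvature of $X$.

In dimension two, the energy $\int\tr S$ is related to the one-harmonic maps
of Trapani and Valli \cite{TV}. The idea of expressing scalar curvature through
a suitably gauged orthonormal frame occurs in Nester's work \cite{Ne}.

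In Section 3 we construct the minimizers and bound their area dilation in
$L^{3/2}$. Section 4 contains the Gauss inequality, proved by a blow-up in the
style of Evans \cite{Ev}. In Section 5 we show that the set where the
penalization acts carries no degree in the limit. The exponent $3/2$ suffices
for this in dimension three, and we do not know a substitute in higher
dimensions. Section 6 proves the corollary.

\section{Preliminaries}

For matrices we write $\ip{A}{B}=\tr(A^TB)$, $|A|^2=\ip AA$ and
$\sym A=\frac12(A+A^T)$. For a vector field $v$ on $\R^3$ we set
$(Dv)_{ai}=\partial_iv^a$, and we take the divergence of a matrix field row by
row. Repeated indices are summed unless a sum is displayed. The sectional
curvature of an orthonormal pair $u,v$ is $\ip{\Rm(u,v)v}{u}$.

\subsection{Basic properties of the second mean curvature}

For a symmetric $3\times3$ matrix $B$, let
\[
\sigma_2(B)=\tfrac12\big((\tr B)^2-|B|^2\big),\qquad
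c(B)=\frac{\partial\sigma_2}{\partial B}=(\tr B)I-B .
\]
To $\omega\in\R^3$ we associate the antisymmetric matrix $\Omega$ with
$\Omega v=\omega\times v$, and for any matrix $F$ we set
$(\ax F)_k=\epsilon_{kia}F_{ai}$. Then
\begin{equation}\label{vector}
\ax Dv=\curl v,\qquad \ip{\Omega}{F}=\omega\cdot\ax F,\qquad
\dv\Omega=-\curl\omega .
\end{equation}
Parts (b) and (c) of the next lemma are the forms in which we use concavity
and divergence structure; compare \cite[Lemma 2.1(b),(e)]{CRS}.

\begin{lemma}\label{sigma}
Let $S$ be symmetric and positive definite.
\begin{itemize}
\item[\rm(a)] The matrix $c(S)$ is positive definite, $\ax(\Omega S)=c(S)\omega$,
and $|\Omega S^{1/2}|^2=\omega\cdot c(S)\omega$.
\item[\rm(b)] If $B\ne0$ is symmetric and $\ip{c(S)}{B}=0$, then
$\sigma_2(B)<0$.
\item[\rm(c)] If $\omega=\nabla\phi$ with $\phi$ smooth, then
$\partial_i\partial_j(\Omega^T\Omega)_{ij}=-2\sigma_2(D^2\phi)$.
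\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is checked in a basis which diagonalizes $S$. In (b) we have
$\tr S\,\tr B=\ip SB$, so $|\tr B|\le|B||S|/\tr S<|B|$. For (c), we have
$\Omega^T\Omega=|\nabla\phi|^2I-\nabla\phi\otimes\nabla\phi$, whose divergence
is $-c(D^2\phi)\nabla\phi$. It remains to note that $c(D^2\phi)$ is
divergence-free and that $\ip{c(B)}{B}=2\sigma_2(B)$.
\end{proof}

\subsection{The energy density}

Let $F$ be a linear map between three-dimensional euclidean spaces, with
singular values $s_1\ge s_2\ge s_3\ge0$. We choose orthonormal bases with
$Fe_i=s_i\bar e_i$ and set $S=(F^TF)^{1/2}$. For $L>0$ define
\[
W(F)=\tr S+\psi(|F|),\qquad \psi(t)=L\,(t/L-1)_+^4 .
\]
The trace norm $\tr S$ is the maximum of $\ip\Phi F$ over all $\Phi$ with
$\Phi^T\Phi\le I$. So $W$ is convex, and its subgradients at $F$ have the form
\begin{equation}\label{subgr}
\Psi=\Phi+\Theta,\qquad \Phi^T\Phi\le I,\qquad \ip\Phi F=\tr S,\qquad
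\Theta=\psi'(|F|)\frac F{|F|},
\end{equation}
where $\Theta=0$ if $|F|\le L$. These conditions force $\Phi e_i=\bar e_i$
whenever $s_i>0$. Hence $F=\Phi S$ and $\Phi^T\Phi S=S$.

\begin{lemma}\label{excess}
Let $\Psi$ be as in \eqref{subgr}, let $S_0$ be symmetric and positive definite
with $|S_0|<L$, and let $R\in O(3)$. Then
$\mathfrak e_R:=\ip{\Psi-R}{F-RS_0}$ satisfies
\begin{equation}\label{four}
\begin{split}
\mathfrak e_R={}&\tfrac12|(\Phi-R)S^{1/2}|^2+\tfrac12|(\Phi-R)S_0^{1/2}|^2\\
&+\tfrac12\ip{I-\Phi^T\Phi}{S_0}+\ip{\Theta}{F-RS_0}.
\end{split}
\end{equation}
The last two terms are comparable to $|I-\Phi^T\Phi|$ and $|\Theta||F|$
respectively, with positive constants depending only on $S_0$ and $L$.
\end{lemma}

\begin{proof}
We have $\ip{\Phi-R}{\Phi S-RS_0}=\ip{I-\sym(R^T\Phi)}{S+S_0}$ and
\[
I-\sym(R^T\Phi)=\tfrac12(\Phi-R)^T(\Phi-R)+\tfrac12(I-\Phi^T\Phi).
\]
Since $(I-\Phi^T\Phi)S=0$, this gives \eqref{four}. The matrix $I-\Phi^T\Phi$ is
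nonnegative. Finally, $\ip\Theta{F-RS_0}$ lies between $|\Theta|(|F|-|S_0|)$ and
$|\Theta|(|F|+|S_0|)$, and $|F|>L$ if $\Theta\ne0$.
\end{proof}

\subsection{Some results from analysis}

Besides standard facts on Sobolev spaces and maximal functions, we use three
results.
\begin{itemize}
\item[(I)] If $X,N$ are closed and $N$ has nonpositive curvature, the harmonic
map heat flow from any smooth map $X\to N$ has a smooth solution for all
times \cite{ES}.
\item[(II)] On a ball $B\subset\R^3$ there is a linear operator $T$, bounded
from $L^p$ to $W^{1,p}$ for every $1<p<\infty$, such that $v-T\curl v$ is a
gradient for every vector field $v\in W^{1,p}(B)$ \cite{IL}.
\item[(III)] On a complete simply connected three-manifold of nonpositive
curvature, $\|u\|_{L^{3/2}}\le C\int|Du|$ for every compactly supported $u$ of
bounded variation \cite{HS}.
\end{itemize}

\section{Existence of minimizers and a first estimate}

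From now on $X,N,f$ are as in Theorem \ref{main}(a), and we may take $f$
smooth. The sectional curvatures of $N$ are at most $-\kappa<0$. Let
$\mathcal H$ be the set of maps in $W^{1,4}(X,N)$ homotopic to $f$. These maps
are H\"older continuous, and smooth maps are dense in $\mathcal H$. For
$h\in\mathcal H$ we write $s_i$ for the singular values of $dh$, and we call
$a=s_1s_2$ the \emph{area dilation}. We fix $L>\max|df|$ and set
\[
\E(h)=\int_XW(dh)\,d\mu,\qquad m_L=\inf_{\mathcal H}\E .
\]
Note that $m_L\le\E(f)$, and that $\E(f)$ does not depend on $L$.

\begin{proposition}\label{exist}
There is a minimizer $h\in\mathcal H$ of $\E$ such that
\begin{equation}\label{apriori}
\int_X|dh|\,d\mu+\int_Xa^{3/2}d\mu\le C_1,
\end{equation}
where $C_1$ does not depend on $L$.
\end{proposition}

\begin{proof}
Let $u_t$ be a smooth solution of the harmonic map heat flow. Then
\[
\nabla_t\,du(e_i)=(\Delta\,du)(e_i)-du(\Ric e_i)
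+\sum_k\Rm^N(du(e_i),du(e_k))\,du(e_k).
\]
For $\delta>0$, the function
$W_\delta(F)=\tr(\delta^2I+F^TF)^{1/2}+\psi(|F|)$ is convex, of class $C^2$, and
depends only on the singular values. Put $w_i=\partial W_\delta/\partial s_i\ge0$.
We pair the equation with $DW_\delta(du)$ and integrate by parts. By convexity
the Laplacian gives a nonpositive term, and so
\[
\frac d{dt}\int_XW_\delta(du)\,d\mu\le
\int_X\Big(C\sum_iw_is_i-\kappa\sum_{i\ne k}w_is_is_k^2\Big)d\mu ,
\]
where $C$ depends only on the Ricci curvature of $X$. Since
$t\psi'(t)\le4t+8\psi(t)$, we have $\sum w_is_i\le8W$. Also
$w_2s_2\ge s_2^2(\delta^2+s_2^2)^{-1/2}$ and $s_1^2s_2\ge a^{3/2}$. Integrating in
time and letting $\delta\to0$, we obtain
\begin{equation}\label{heat}
\E(u_t)+\kappa\int_0^t\!\int_Xa^{3/2}\,d\mu\,d\tau
\le\E(u_0)+8C\int_0^t\E(u_\tau)\,d\tau .
\end{equation}

Choose smooth $u_0^j\in\mathcal H$ with $\E(u^j_0)\le m_L+j^{-2}$, and let
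$u^j_t$ be the flow given by (I). By Gronwall's inequality,
$\E(u^j_t)\le e^{8Ct}(m_L+j^{-2})$. Since $\E(u^j_{1/j})\ge m_L$, inequality
\eqref{heat} provides $t_j\in(0,1/j)$ such that $h_j=u^j_{t_j}$ satisfies
$\int a^{3/2}\le C'$, with $C'$ independent of $j$ and $L$.

The maps $h_j$ form a minimizing sequence, and they are bounded in $W^{1,4}$.
A subsequence converges weakly and uniformly to some $h\in\mathcal H$, which is
a minimizer because $W$ is convex. The $2\times2$ minors of $dh_j$ converge
weakly in $L^2$ to those of $dh$, and $a$ is the operator norm of
$\Lambda^2dh$. Hence the bound on $\int a^{3/2}$ passes to the limit. Finally,
$\int|dh|\le m_L\le\E(f)$.
\end{proof}

\begin{lemma}\label{EL}
There is a section $\Psi\in L^{4/3}$ of $T^*X\otimes h^*TN$ which is a
subgradient of $W$ at $dh$ almost everywhere, and such that
\begin{equation}\label{el}
\int_X\ip{\Psi}{\nabla Y}\,d\mu=0\qquad\text{for all }Y\in W^{1,4}(h^*TN).
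\end{equation}
\end{lemma}

\begin{proof}
Let $W'(F;G)$ be the one-sided derivative of $W$ at $F$ in the direction $G$.
Then $p(G)=\int W'(dh;G)\,d\mu$ is a continuous sublinear functional on $L^4$.
After parallel transport, the differential of $\exp_h(tY)$ equals
$dh+t\nabla Y+O(t^2)(|dh|+|\nabla Y|)$. Minimality therefore gives
$p(\nabla Y)\ge0$. By the Hahn--Banach theorem there is a linear functional,
dominated by $p$, which vanishes on every $\nabla Y$. It is represented by some
$\Psi\in L^{4/3}$, and the domination means that $\Psi$ is a subgradient almost
everywhere.
\end{proof}

\section{The Gauss inequality and its consequence}

Let $h$ and $\Psi=\Phi+\Theta$ be as in the previous section. At a point where
$dh(e_i)=s_i\bar e_i$, let $K_{ij}<0$ be the sectional curvature of $N$ on the
plane spanned by $\bar e_i,\bar e_j$, and set
\[
\K=-\sum_{i\ne j}K_{ij}\,s_is_j .
\]
If $h$ is the Gauss map of a convex spacelike hypersurface, the Gauss equation
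reads $\Sc+\K=0$. For our minimizers one half of this equation survives.

\begin{theorem}\label{gauss}
At almost every point of $X$ where $dh$ is invertible and $|dh|<L$, we have
$\Sc+\K\le0$.
\end{theorem}

\begin{proof}
Let $x_0$ be such a point which is also a Lebesgue point of $\Phi$, and of
$dh$ in the $L^4$ sense. We use normal coordinates centred at $x_0$ and at
$h(x_0)$, with the associated radially parallel orthonormal frames. In these
frames we regard $dh$, $\Phi$, $\Theta$ as matrices, and we call the first of
them $F$. We can arrange that $F(x_0)=S_0$ is diagonal and positive, so that
$\Phi(x_0)=I$. We write $c=c(S_0)$. Constants in this proof may depend on $x_0$
and $L$. Suppose, for a contradiction, that
\begin{equation}\label{contra}
\beta:=\tfrac12(\Sc+\K)(x_0)>0 .
\end{equation}

\emph{Step 1: choice of the scales.} With $\mathfrak e_R$ as in Lemma
\ref{excess}, define
\[
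\mathcal X(r)=r^2+\min_{R\in O(3)}\frac1{|B_r|}\int_{B_r}\mathfrak e_R\,dx .
\]
Taking $R=I$ shows that $\mathcal X(r)\to0$ as $r\to0$. Since
$\mathcal X(r)\ge r^2$, there is a sequence $r_j\to0$ with
\begin{equation}\label{doubling}
\mathcal X(r_j/2)\ge\tfrac18\mathcal X(r_j)=:\tfrac18\eps_j^2 .
\end{equation}
Otherwise $\mathcal X$ would decay like $r^3$ along dyadic scales. We may assume
that $r_j^2/\eps_j^2\to\theta\in[0,1]$. Let $R_j$ realize the minimum for
$r=r_j$. By \eqref{four}, $R_j\to I$.

We rotate the coordinates and the frame on $N$ by $R_j$, and we dilate both
coordinate systems by $1/r_j$. This gives maps $h_j(x)=r_j^{-1}R_j^Th(r_jx)$ and
matrix fields $F_j=\Phi_jS_j$ and $\Theta_j$ on the unit ball $B$. Put
\[
v_j=h_j-S_0x,\qquad E_j=\Phi_j-I,\qquad G_j=E_j+\Theta_j,\qquad
\mathfrak e_j=\ip{G_j}{F_j-S_0}.
\]
By the choice of $x_0$ and Morrey's inequality, $v_j\to0$ in $W^{1,4}(B)$ and
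uniformly, $S_j\to S_0$ in $L^4$, and $G_j\to0$ in $L^{4/3}$. The frames differ
from the coordinate frames by $O(r_j^2)$, so
\begin{equation}\label{frames}
|F_j-Dh_j|\le Cr_j^2|Dh_j| .
\end{equation}
We have $\int_B\mathfrak e_j\le C\eps_j^2$ and
\begin{equation}\label{symE}
\sym E_j=-\tfrac12E_j^TE_j-\tfrac12(I-\Phi_j^T\Phi_j).
\end{equation}
Thus Lemma \ref{excess} gives
\begin{equation}\label{bounds}
\int_B\Big(|E_j|^2+|E_jS_j^{1/2}|^2+|\sym E_j|+|\Theta_j|\Big)dx\le C\eps_j^2 .
\end{equation}

\emph{Step 2: the rescaled equation.} In a radially parallel frame we have
\[
\ip{\nabla_Ve_i}{e_k}=\tfrac12\ip{\Rm(x,V)e_i}{e_k}+O(|x|^2|V|),
\]
and in particular $\dv e_i=-\frac12\Ric(x,e_i)+O(|x|^2)$. We apply \eqref{el} to
$Y=\xi^a\bar e_a(h)$ and integrate by parts the term $e_i(\xi^i)$, which comes
from the summand $I$ of $\Psi$. After rescaling we find, for
$\xi\in W_0^{1,4}(B,\R^3)$,
\begin{equation}\label{resc}
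\int_B\ip{G_j}{D\xi}\,dx=-r_j^2\int_Bb\cdot\xi\,dx+o(r_j^2)\,\|\xi\|_{W^{1,4}},
\end{equation}
where $b$ is the linear vector field given by
\[
b(x)\cdot\xi=\tfrac12\Ric^X(x,\xi)
+\tfrac12\sum_i\ip{\Rm^N(S_0x,S_0e_i)\xi}{e_i}.
\]
Indeed, replacing frames and volume element by the euclidean ones in the term
containing $G_j$ costs $Cr_j^2\int|G_j||D\xi|$. The connection term of $N$ is
\[
\tfrac12r_j^2\sum_i\ip{\Rm^N(h_j,F_je_i)\xi}{(I+G_j)e_i}
+O(r_j^3)\,|F_j||I+G_j||\xi| ,
\]
and here $F_j\to S_0$ in $L^4$ and $G_j\to0$ in $L^{4/3}$. Taking the trace of
$b$, we get
\begin{equation}\label{divb}
\dv b=\tfrac12\Sc-\tfrac12\sum_{i\ne k}K_{ik}s_is_k=\beta .
\end{equation}

\emph{Step 3: the linear limit.} By \eqref{bounds}, a subsequence of
$E_j/\eps_j$ converges weakly in $L^2$ to an antisymmetric field $\Omega$, with
associated vector field $\omega$. Since $S_j^{1/2}\to S_0^{1/2}$ in $L^8$, also
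\[
\eps_j^{-1}E_jS_j^{1/2}\rightharpoonup\Omega S_0^{1/2}\ \text{ in }L^2,\qquad
\eps_j^{-1}E_jS_j\rightharpoonup\Omega S_0\ \text{ in }L^{8/5}.
\]
Dividing \eqref{resc} by $\eps_j$ gives $\dv\Omega=0$, so $\omega=\nabla\phi$
for some $\phi$. On the other hand, $F_j=S_j+E_jS_j$ with $S_j$ symmetric. By
\eqref{vector}, \eqref{frames} and Lemma \ref{sigma}(a),
\begin{equation}\label{curl}
\eps_j^{-1}\curl v_j\rightharpoonup c\,\omega\qquad\text{in }L^{8/5}.
\end{equation}
A curl is divergence-free, and therefore
\begin{equation}\label{linear}
\dv(c\,\nabla\phi)=\ip{c}{D^2\phi}=0 .
\end{equation}
This equation is elliptic with constant coefficients, so $\phi$ is smooth in
$B$.

\emph{Step 4: strong convergence.} Using (II), write $v_j=\nabla q_j+z_j$, where
$z_j=T\curl v_j$ and $q_j$ has mean zero. Then $z_j\to0$ in $W^{1,4}$ and
$q_j\to0$ in $W^{2,4}$. In particular $z_j$, $q_j$ and $\nabla q_j$ tend to zero
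uniformly. By \eqref{curl} and the compact embedding of $W^{1,8/5}$ in $L^2$,
the fields $z_j/\eps_j$ converge in $L^2$ to some $z\in W^{1,8/5}$ with
$\curl z=c\,\omega$.

Fix a nonnegative $\eta\in C_c^\infty(B)$. By \eqref{frames}, and by
\eqref{resc} with $\xi=\eta v_j$,
\[
\int_B\eta\,\mathfrak e_j=\int_B\eta\ip{G_j}{Dv_j}+o(\eps_j^2)
=-\int_B\ip{G_j}{v_j\otimes\nabla\eta}+o(\eps_j^2).
\]
The part $\nabla q_j$ of $v_j$ is negligible here. To see this, write
\[
\nabla q_j\otimes\nabla\eta
=\big(2\sym(\nabla q_j\otimes\nabla\eta)+q_jD^2\eta\big)-D(q_j\nabla\eta).
\]
The first term is symmetric and tends to zero uniformly, so it contributes
$o(\eps_j^2)$ by \eqref{bounds}. The second contributes $o(r_j^2)$ by
\eqref{resc}. Moreover $\int|\Theta_j||z_j|=o(\eps_j^2)$. Using $\dv\Omega=0$,
\eqref{vector} and Lemma \ref{sigma}(a), we conclude that
\begin{align*}
\lim_{j\to\infty}\eps_j^{-2}\int_B\eta\,\mathfrak e_j
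&=-\int_B\ip{\Omega}{z\otimes\nabla\eta}=\int_B\eta\ip{\Omega}{Dz}\\
&=\int_B\eta\,\omega\cdot c\,\omega=\int_B\eta\,|\Omega S_0^{1/2}|^2 .
\end{align*}
Now decompose $\mathfrak e_j$ into the four nonnegative terms of \eqref{four},
with $R=I$. By weak lower semicontinuity, each of the first two accounts for at
least half of this limit. Hence each accounts for exactly half, and the other
two for nothing. This shows that
\begin{equation}\label{strong}
\begin{gathered}
\eps_j^{-1}E_j\to\Omega,\qquad
\eps_j^{-1}E_jS_j^{1/2}\to\Omega S_0^{1/2}\qquad\text{in }L^2_{\rm loc},\\
\eps_j^{-2}\big(|I-\Phi_j^T\Phi_j|+|\Theta_j||F_j|\big)\to0
\qquad\text{in }L^1_{\rm loc}.
\end{gathered}
\end{equation}

\emph{Step 5: the quadratic limit.} Take $\xi=\nabla\eta$ in \eqref{resc} and
divide by $\eps_j^2$. Only the symmetric part of $G_j$ contributes. From
\eqref{symE}, \eqref{strong} and \eqref{divb} we obtain
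\[
-\frac12\int_B\ip{\Omega^T\Omega}{D^2\eta}=\theta\beta\int_B\eta .
\]
By Lemma \ref{sigma}(c), this says that $\sigma_2(D^2\phi)=\theta\beta\ge0$ in
$B$. In view of \eqref{linear}, Lemma \ref{sigma}(b) forces $D^2\phi=0$. So
$\Omega$ is constant and, by \eqref{contra}, $\theta=0$.

We can now improve the rotation. Let $R_j'=\exp(\eps_j\Omega)$, so that
$(R_j'-I)/\eps_j\to\Omega$. By \eqref{strong}, each of the four terms of
\eqref{four} for $\Phi_j$ and $R=R_j'$ has integral $o(\eps_j^2)$ over
$B_{1/2}$. Since also $r_j^2=o(\eps_j^2)$, we get
$\mathcal X(r_j/2)=o(\eps_j^2)$. This contradicts \eqref{doubling}.
\end{proof}

Let $\alpha=\sqrt{\det P}\,d\mu_g$, regarded as a $3$-form on $N$.

\begin{corollary}\label{jac}
Almost everywhere on $\{|dh|<L\}$ we have $|h^*\alpha|\le(\Sc_-/6)^{3/2}$.
\end{corollary}

\begin{proof}
We may assume that $dh$ is invertible. Let $P_{ii}=\ip{P\bar e_i}{\bar e_i}$. The
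arithmetic-geometric mean inequality and Hadamard's inequality
$P_{11}P_{22}P_{33}\ge\det P$ give
\[
\K=2(P_{11}s_2s_3+P_{22}s_1s_3+P_{33}s_1s_2)
\ge6\big(\sqrt{\det P}\,s_1s_2s_3\big)^{2/3}=6\,|h^*\alpha|^{2/3}.
\]
The claim follows from Theorem \ref{gauss}.
\end{proof}

\section{Uniform bound for the degree}

The set $\{|dh|\ge L\}$ has small measure, but the Jacobian might concentrate
on it. It is known from nonlinear elasticity that an $L^{3/2}$ bound on the
cofactors prevents such cavitation \cite{MQY}. We prove the quantitative
version that we need by a Whitney decomposition.

\begin{lemma}\label{whitney}
There is a constant $C_2$, depending only on $X$ and $N$, such that for every
$h\in W^{1,4}(X,N)$ and every $\Lambda>C_2\int_Xa\,d\mu$,
\begin{equation}\label{cav}
\Big|\int_Xh^*\alpha\Big|\le\int_{\{a\le\Lambda\}}|h^*\alpha|\,d\mu
+C_2\Lambda^{1/2}\int_{\{a\ge\Lambda/2\}}a\,d\mu .
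\end{equation}
\end{lemma}

\begin{proof}
The right hand side is upper semicontinuous under strong convergence in
$W^{1,4}$, so we may assume that $h$ is smooth. Fix $r_0$ smaller than the
injectivity radius of $X$.

Let $Q$ be a set of finite perimeter contained in a ball of radius less than
$r_0$. On this ball, lift $h$ to a map $\tilde h$ into the universal cover
$\tilde N$. Let $u(y)$ be the number of preimages of $y$ in $Q$, counted with
the sign of the Jacobian. For a smooth vector field $Z$ on $\tilde N$ with
$|Z|\le1$, the area formula and Stokes' theorem give
\[
\int_{\tilde N}u\dv Z\,d\mu=\int_Qd\,\tilde h^*(\iota_Zd\mu)\le
\int_{\partial^*Q}a .
\]
The function $u$ is integer valued, so $|u|\le|u|^{3/2}$. Hence (III) implies
\begin{equation}\label{isop}
\Big|\int_Qh^*\alpha\Big|\le C\int_{\tilde N}|u|\,d\mu
\le C\Big(\int_{\partial^*Q}a\Big)^{3/2}.
\end{equation}

Let $U$ be the union of all open balls of radius less than $r_0$ on which the
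average of $a$ exceeds $\Lambda$. Then $a\le\Lambda$ outside $U$, and the maximal
inequality gives
\begin{equation}\label{weak}
|U|\le C\Lambda^{-1}\int_{\{a\ge\Lambda/2\}}a\,d\mu .
\end{equation}
If $C_2$ is large, it follows that $U$ contains no ball of radius $r_0/2$.

Put $\rho(x)=\frac1{20}\operatorname{dist}(x,X\setminus U)$. By Vitali's lemma
there are points $x_i\in U$, with $\rho_i=\rho(x_i)$, such that the balls
$B(x_i,\rho_i/5)$ are disjoint and the balls $B(x_i,\rho_i)$ cover $U$. Since
$\rho$ is $\frac1{20}$-Lipschitz, each $B(x_i,2\rho_i)$ meets a bounded number
of the balls $B(x_k,2\rho_k)$, all of comparable radius. The ball
$B(x_i,21\rho_i)$ is not contained in $U$, so the average of $a$ on it is at
most $\Lambda$. We can therefore choose a ball $B_i$, with centre $x_i$ and
radius between $\rho_i$ and $2\rho_i$, such that
$\int_{\partial B_i}a\le C\Lambda\rho_i^2$.

The sets $Q_i=B_i\setminus\bigcup_{k<i}B_k$ partition $U$ and satisfy
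$\int_{\partial^*Q_i}a\le C\Lambda\rho_i^2$. By \eqref{isop},
\[
\Big|\int_Uh^*\alpha\Big|\le C\Lambda^{3/2}\sum_i\rho_i^3\le C\Lambda^{3/2}|U| .
\]
Together with \eqref{weak}, this proves \eqref{cav}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h$ be the minimizer of Proposition \ref{exist}. Since it is homotopic to
$f$, we have $\int_Xh^*\alpha=\deg f\cdot\V(N,g)$. By \eqref{apriori} there is
$\Lambda_0>C_2\int a\,d\mu$, independent of $L$. Moreover,
\[
\int_0^\infty\Big(\Lambda^{1/2}\int_{\{a\ge\Lambda/2\}}a\,d\mu\Big)
\frac{d\Lambda}\Lambda=2^{3/2}\int_Xa^{3/2}d\mu\le2^{3/2}C_1 .
\]
So for $L>\Lambda_0^2$ we can find $\Lambda\in[\Lambda_0,L^{1/2}]$ for which the
last term of \eqref{cav} is at most $C/\log(L^{1/2}/\Lambda_0)$.

On $\{a\le\Lambda\}$ we have $s_1s_2s_3\le\Lambda^{3/2}\le L^{3/4}$, and the set
$\{|dh|\ge L\}$ has measure at most $C_1/L$. On its complement we apply
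Corollary \ref{jac}. Then \eqref{cav} becomes
\[
|\deg f|\,\V(N,g)\le\int_X\Big(\frac{\Sc_-}6\Big)^{3/2}d\mu
+CL^{-1/4}+\frac C{\log(L^{1/2}/\Lambda_0)} ,
\]
with $C$ independent of $L$. Letting $L\to\infty$ proves (a), and hence (b).
\end{proof}

\section{Volume under Dehn filling and drilling}

We use metrics on solid tori of the kind introduced in the $2\pi$ theorem of
Gromov and Thurston (see \cite{BH,FKP}), chosen so as to make $\V$ large. Let
$\vartheta\in\R/2\pi\mathbb Z$. The principal sectional curvatures of
\begin{equation}\label{warp}
dr^2+p(r)^2d\vartheta^2+k(r)^2dz^2
\end{equation}
are $-p''/p$, $-k''/k$ and $-p'k'/(pk)$. Consequently
\[
\sqrt{\det P}\,d\mu=\sqrt{p'p''k'k''}\;dr\,d\vartheta\,dz .
\]

\begin{lemma}\label{tube}
Let $p_0,k_0$ be smooth and positive near $r=0$, with positive first and second
derivatives. Set $A=p_0'(0)$ and $B=k_0'(0)$. Assume that $A>1$, that
$k_0'/p_0'$ is nondecreasing, and that $Bp_0(0)\le Ak_0(0)$. Then for each
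$\delta>0$ there is a smooth negatively curved metric \eqref{warp} on
$D^2\times\R$, with $-\rho\le r\le0$ for some $\rho>0$, such that
$(p,k)=(p_0,k_0)$ near $r=0$ and the integral of $\sqrt{\det P}$ per unit of $z$
is at least
\[
\pi B\sqrt{A^2-1}-\delta .
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\zeta$ on $[0,B]$, with $\zeta'>0$ on $(0,B]$ and
$\zeta(y)\ge Ay/B$, such that $\zeta(k_0'(r))=p_0'(r)$ for small $r\le0$ and
\[
\zeta(y)=\big(1+(A^2-1)y^2/B^2\big)^{1/2}\qquad\text{for }y\le B-\delta' ,
\]
where $\delta'>0$ is small. Let $y:[-\rho,0]\to[0,B]$ be smooth, with $y'>0$,
equal to a multiple of $r+\rho$ near $-\rho$ and to $k_0'$ near $0$. Put
\[
p(r)=\int_{-\rho}^r\zeta(y)\,dt,\qquad k(r)=k_0(0)-\int_r^0y\,dt .
\]
Since $\rho\le p(0)\le A\rho$, we can achieve $p(0)=p_0(0)$ by letting $y$ depend
continuously on $\rho$. Then $(p,k)=(p_0,k_0)$ near $0$, and
$k(-\rho)>k_0(0)-Bp_0(0)/A\ge0$.

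As functions of $r+\rho$ near zero, $p$ is odd with derivative one at zero and
$k$ is even. So the metric is smooth on the axis. The three curvatures are
negative, also in the limit $r\to-\rho$. The integral in question is
$2\pi\int_0^B(\zeta\zeta'y)^{1/2}dy$, and the interval $[0,B-\delta']$ already
contributes $\pi\sqrt{A^2-1}\,(B-\delta')^2/B$.
\end{proof}

The metrics of the lemma are invariant under screw motions, so they descend to
solid tori. We also use Thurston's Dehn filling theorem \cite{Th}: sufficiently
long fillings of a cusped hyperbolic manifold are hyperbolic manifolds or
orbifolds, and their volumes converge to that of the cusped manifold.

\begin{proof}[Proof of Corollary \ref{dehn}]
(a) Suppose first that all cusps are filled. Near $\partial C_i$ the hyperbolic
metric has the form \eqref{warp}, with $p_0=\frac{\ell_i}{2\pi}e^r$ and
$k_0=e^r$. The $\vartheta$-circles represent the slope, and the period in $z$ is
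$|\partial C_i|/\ell_i=2\vol(C_i)/\ell_i$. We replace each $C_i$ by the solid
torus of Lemma \ref{tube}. This gives negatively curved metrics on $M'$. As
$\delta\to0$, our lower bound for the contribution of the $i$-th torus to $\V$
tends to
\[
\frac{2\vol(C_i)}{\ell_i}\,\pi\sqrt{\frac{\ell_i^2}{4\pi^2}-1}
=\vol(C_i)\sqrt{1-(2\pi/\ell_i)^2}.
\]
The rest of the manifold contributes $\vol(M)-\sum\vol(C_i)$, and Theorem
\ref{main}(b) gives the claim. If some cusps are left unfilled, $M'$ is still
hyperbolic \cite{FKP}. We fill the remaining cusps along slopes whose lengths
tend to infinity, and pass to the limit.

(b) The manifold $M\setminus\gamma$ is hyperbolic \cite{Ko}. For large $q$, so is
the orbifold $O_q$ with underlying space $M$ and singular locus $\gamma$ of
order $q$, and $\vol(O_q)\to\vol(M\setminus\gamma)$. By Selberg's lemma, $O_q$ is
covered by a closed hyperbolic manifold $\hat M$, with some degree $D$.

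The metric of $M$ pulls back to a cone metric on $\hat M$, with angle $2\pi q$
along a link of total length $D\lambda/q$. Near the boundary of the lifted tubes
it has the form \eqref{warp}, with $p_0=q\sinh(\varrho+r)$ and
$k_0=\cosh(\varrho+r)$. The lifted tubes have total volume
$D\pi\lambda\sinh^2\varrho$. We replace them by the solid tori of Lemma
\ref{tube}, apply Theorem \ref{main}(b) to $\hat M$, and divide by $D$. As
$\delta\to0$ we obtain
\[
\vol(O_q)\ge\vol(M)+\pi\lambda\sinh\varrho\,
\Big(\sqrt{\cosh^2\varrho-q^{-2}}-\sinh\varrho\Big).
\]
The assertion follows by letting $q\to\infty$.
\end{proof}

\end{document}
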